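# Four cusps or linearly many: caustics by reflection in convex billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bor and Tabachnikov proved that the $n$-th caustic by reflection from a generic point inside an oval has at least four cusps. We improve four to $cn$, for all large $n$, for every oval other than an ellipse and every source off one line segment. For an ellipse we prove that there are exactly four cusps, all ordinary, for every $n$ and every non-focal source. This settles both conjectures of Bor and Tabachnikov. The second proof also shows that all higher conjugate loci of a non-umbilic point on a triaxial ellipsoid have exactly four cusps.

## 1. Introduction

Let $\gamma$ be an oval, that is, a smooth strictly convex closed plane curve. Let $O$ be a point inside it. An oriented line with direction $\alpha$ has equation $x\sin\alpha-y\cos\alpha=p$. The billiard map $T$ acts on the oriented lines meeting $\gamma$ and preserves the area form $d\alpha\wedge dp$.

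After $n$ reflections, the rays from $O$ form a regular closed curve $(\alpha(t),p(t))$ in the cylinder of lines. Put $\mathbf v=(\sin\alpha,-\cos\alpha,-p)$. The envelope of these rays is the *$n$-th caustic* $\Gamma_n=[\mathbf v\times\mathbf v']\subset\mathbb{RP}^2$. Up to a nonvanishing factor, its signed speed is
$$W=-\det(\mathbf v,\mathbf v',\mathbf v'')=\alpha'p''-\alpha''p'+p\,\alpha'^3. \tag{1}$$
Zeros of $W$ are singular points of $\Gamma_n$. At a sign change of $W$ the caustic reverses direction. Simple zeros are ordinary (semicubical) cusps.

We define the *number of cusps* $N_n(O)$ as the number of sign changes of $W$. Under the general position assumption made throughout [BT], all singularities are ordinary cusps and $N_n(O)$ counts them. We do not need that assumption.

### Previous results

Bor and Tabachnikov [BT] proved that $N_n(O)\ge4$ for generic $O$. Tabachnikov [T] extended this bound to projective Finsler metrics. Two conjectures were made in [BT] and refined by Bor, Spivakovsky and Tabachnikov [BST].

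1. For an ellipse and a non-focal source, every $\Gamma_n$ has exactly four cusps, all ordinary.
2. For any other oval, there are an $n$ and an open set of sources for which $\Gamma_n$ has more than four cusps.

The first conjecture is known for circles [BST, Theorem 2]. It is also known for $n=1$; see Bruce, Giblin and Gibson [BGG] and Uskova [U]. For a general ellipse, [BST, Theorem 1] shows that $W$ vanishes on the four rays tangent at $O$ to the confocal conics through $O$. (An axis replaces a degenerate conic.) That theorem does not exclude further cusps. I know of no earlier proof of the second conjecture.

On a triaxial ellipsoid, Itoh and Kiyohara [IK] proved Jacobi's statement that the first conjugate locus of a non-umbilic point has four cusps. Sinclair [S] conjectured the same for all higher conjugate loci. This is listed as open in [BT] and [U].

### New results

A *diameter* of $\gamma$ is a chord of maximal length.

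**Theorem 1.** *Let $\gamma$ be an oval that is not an ellipse, and let $PQ$ be a diameter. For each $\eta>0$ there are $c>0$ and $n_0$ such that*
$$N_n(O)\ge cn$$
*for all $n\ge n_0$ and all interior points $O$ at distance at least $\eta$ from the line $PQ$.*

**Theorem 2.** *Let $\gamma$ be an ellipse and $O$ an interior point that is not a focus. For every $n\ge1$, the function $W$ has exactly four zeros, all simple. Thus $\Gamma_n$ has exactly four cusps, all ordinary.*

So for any source off a diameter, either $N_n=4$ for all $n$ and the table is an ellipse, or $\liminf N_n/n>0$. Some sources must be excluded from Theorem 1; see §2.5.

**Theorem 3.** *For every $n\ge 1$, the $n$-th conjugate locus of a non-umbilic point on a triaxial ellipsoid has exactly four singular points as a parametrized curve. All four are ordinary cusps.*

The proof of Theorem 1 uses length-maximizing trajectories, in the spirit of Birkhoff and of Aubry–Mather theory. Its last step is inspired by Innami's theorem [I], that convex caustics with rotation numbers tending to $1/2$ force an ellipse, and by the proof of Arnold and Bialy [AB]. Theorems 2 and 3 use Jacobi's separation of variables. The use of signs of abelian integrals to study conjugate loci goes back to Itoh and Kiyohara [IK, IK2].

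## 2. Proof of Theorem 1

We construct many length-maximizing trajectories from $O$ to $P$. If there are few cusps, many of them lie on one arc of the caustic without cusps. We show that such an arc is a long convex spiral, and that a limit of these spirals forces $\gamma$ to be an ellipse.

Parametrize $\gamma$ counterclockwise by arc length $s\in\mathbb R$. Let $L$ be its perimeter and $D=|PQ|$. Interchanging $P$ and $Q$ if necessary, choose coordinates such that
$$P=\gamma(0)=(0,0),\qquad Q=\gamma(q)=(-D,0),\qquad 0<q<L,$$
and $O$ lies below the $x$-axis. A diameter is normal to $\gamma$ at both ends. So the table lies in the strip $-D\le x\le0$, and $\gamma([0,q])$ is its upper arc. Let $\beta(s)$ be the continuous direction angle of $\gamma'(s)$ with $\beta(0)=\pi/2$.

For $t\in[0,q]$, consider the trajectory from $O$ that first hits $\gamma(t)$. Denote its successive impact parameters by $s_1=t,s_2,\dots$, with $0<s_{j+1}-s_j<L$. Let $\varphi_j\in(0,\pi)$ be its angles with the tangents. Its direction after $j$ reflections, lifted to $\mathbb R$, is $\alpha_j$, where
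$$\alpha_{j-1}=\beta(s_j)-\varphi_j,\qquad \alpha_j=\beta(s_j)+\varphi_j. \tag{2}$$

Let $J$ be the set of initial rays with $t\in[0,q]$. Then
$$T(J)\cap J=\varnothing. \tag{3}$$
Indeed, rays in $J$ point upward, whereas a ray that leaves the upper arc and passes through $O$ points downward.

For fixed $n$, call $t$ *good* if $s_1'(t),\dots,s_n'(t)>0$ and $s_{n+1}'(t)\ge0$.

### 2.1. Many good trajectories

**Lemma 4.** *For every $\varepsilon>0$ there are $\delta>0$ and $n_1$, depending only on $\gamma,\eta,\varepsilon$, with the following property. If $n\ge n_1$ and $k$ is an integer with $|k-n/2|\le\delta n$, then there is a good $t_k\in(0,q)$ with*
$$s_{n+1}(t_k)=kL,\qquad |\alpha_n(t_k)-2\pi k|<\varepsilon .$$

*Proof.* Below, $o(1)$ denotes a quantity that tends to zero as $\delta\to0$ and $n\to\infty$, uniformly in $k$ and $O$.

Put $f(s)=|\gamma(s)-O|$ and $\ell_j=|\gamma(s_{j+1})-\gamma(s_j)|$. Maximize
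$$\mathcal A=f(s_1)+\ell_1+\dots+\ell_n$$
over the compact set of chains satisfying
$$s_1\in[0,q],\qquad 0\le s_{j+1}-s_j\le L,\qquad s_{n+1}=kL .$$
One such chain consists of $\min(k,n-k)$ round trips $PQP$, followed by links of length zero with steps $0$ or $L$. Hence a maximizer satisfies
$$\sum_j(D-\ell_j)\le(2\delta n+1)D. \tag{4}$$

*No link of a maximizer has length zero.* Otherwise delete that link, and choose a link $s\to s'$ of positive length. If the deleted step was $0$, replace the chosen link by $s\to r\to s'$ with $s<r<s'$. If it was $L$, use $s\to r\to s'+L$ with $s'<r<s+L$. After the corresponding shifts of the other parameters by $L$, we have an admissible chain. It is longer, by strict convexity.

*The last link is almost normal to $\gamma$ at $P$.* By (4), there are three consecutive links, not including the first or last, with lengths $\ell_j,\ell_{j+1},\ell_{j+2}=D-o(1)$. Two diameters with a common endpoint coincide. By compactness, $s_{j+2}=s_j+L+o(1)$.

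Delete $s_{j+1}$ and $s_{j+2}$, and subtract $L$ from all later parameters. The steps remain admissible, and the loss of length is $2D+o(1)$. Now append the round trip $PQP$. The result is an admissible chain whose value is within $o(1)$ of the maximum.

In this chain the old last link meets a diameter at $P$. Let $\varphi$ be the angle of that link with the tangent at $P$. Move their common vertex a distance $h$ along $\gamma$, in the direction that lengthens the old link. This is admissible for $h\le h_0(\gamma)$, because a step close to $0$ or $L$ moves away from that value. By convexity of the norm and Taylor's formula for $\gamma$, the gain is at least $h|\cos\varphi|-Kh^2$, with $K=K(\gamma)$. The gain is at most $o(1)$ for each such $h$. Hence $\cos\varphi=o(1)$.

*The parameter $s_1$ lies in $(0,q)$.* Suppose $s_1\in\{0,q\}$. Repeat the preceding argument, inserting the round trip at the beginning instead of the end. This gives $\cos\varphi_1=o(1)$, where $\varphi_1$ is the initial angle of the first link. But
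$$\frac{\partial\mathcal A}{\partial s_1}=f'(s_1)-\cos\varphi_1,\qquad f'(0)\ge\frac\eta D,\qquad f'(q)\le-\frac\eta D .$$
So moving $s_1$ into $(0,q)$ increases $\mathcal A$, a contradiction.

The maximizer is therefore a critical point in $s_1,\dots,s_n$, that is, a billiard trajectory from $O$. Put $t_k=s_1$. By (2), $\alpha_n(t_k)=2\pi k+o(1)$.

*The parameter $t_k$ is good.* The Hessian $H$ of $\mathcal A$ in $s_1,\dots,s_n$ is negative semidefinite and tridiagonal. Its off-diagonal entries are the mixed derivatives
$$b_j=\frac{\partial^2\ell_j}{\partial s_j\partial s_{j+1}}=\frac{\sin\varphi_j\sin\varphi_{j+1}}{\ell_j}>0 .$$
Put $\xi_j=s_j'(t_k)$, so that $\xi_1=1$. Differentiating the reflection law gives
$$b_{j-1}\xi_{j-1}+H_{jj}\xi_j+b_j\xi_{j+1}=0\qquad(1\le j\le n),$$
with the first term absent for $j=1$.

Suppose that $r\le n$ is the first index with $\xi_{r+1}\le0$. The vector $w=(\xi_1,\dots,\xi_r,0,\dots,0)$ satisfies $w\cdot Hw=-b_r\xi_r\xi_{r+1}\ge0$. Semidefiniteness gives $\xi_{r+1}=0$ and $Hw=0$. If $r<n$, then $(Hw)_{r+1}=b_r\xi_r\neq0$. So $r=n$, and $t_k$ is good. ∎

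### 2.2. Between two good trajectories

**Lemma 5.** *Let $t'<t''$ be good, and suppose that $W\ge0$ on $[t',t'']$ or $W\le0$ on $[t',t'']$. Then $\alpha_n'>0$ on $[t',t'']$.*

*Proof.* From (2), and by differentiating the direction of a chord,
$$\alpha_{j-1}'+\alpha_j'=2\beta'(s_j)s_j',\qquad s_j'\sin\varphi_j+s_{j+1}'\sin\varphi_{j+1}=\ell_j\alpha_j'.$$
Set $x_{2j}=\alpha_j'$ and $x_{2j-1}=s_j'\sin\varphi_j$. These equations take the form
$$x_{m-1}+x_{m+1}=c_mx_m,$$
with continuous real coefficients $c_m(t)$. We have $x_0,x_1>0$ for all $t$. At a good $t$, all of $x_0,\dots,x_{2n}$ are positive.

Put $Z_m=x_m+ix_{m-1}$. Then $Z_{m+1}=iZ_m+c_mx_m$. The numbers $Z_{m+1}$ and $iZ_m$ have the same imaginary part, and they are equal when it vanishes. By induction, no $Z_m$ vanishes, and $Z_{m+1}/(iZ_m)$ never lies in $(-\infty,0]$.

We can therefore define continuous arguments $\theta_m(t)$ of $Z_m(t)$ by
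$$\theta_1\in(0,\pi/2),\qquad \theta_{m+1}=\theta_m+\frac\pi2+\operatorname{Arg}\frac{Z_{m+1}}{iZ_m},$$
where $\operatorname{Arg}\in(-\pi,\pi)$. At a good $t$ we have $\theta_m\in(0,\pi/2)$ for all $m\le2n$. Indeed, inductively $\theta_{m+1}$ lies in $(-\pi/2,2\pi)$ and is an argument of a point in the open first quadrant.

Let $(\alpha,p)$ be the ray after $n$ reflections, so $\alpha=\alpha_n$. Choose $z(t)$ with $z'=p\alpha'$, and put
$$Y=\alpha'+i(p'+z\alpha').$$
Direct differentiation gives $\operatorname{Im}(\overline YY')=W$.

Since $p=\det(\gamma(s_n),e^{i\alpha})$, we have $p'=x_{2n-1}+\langle\gamma(s_n),e^{i\alpha}\rangle x_{2n}$. Thus $Y$ and $Z_{2n}$ have the same real part, and they are equal when it vanishes. Consequently
$$\Theta=\theta_{2n}+\operatorname{Arg}(Y/Z_{2n})$$
is a continuous argument of $Y$. At good parameters $|\Theta|<3\pi/2$ and $\operatorname{Re}Y>0$, so $|\Theta|<\pi/2$.

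Finally, $\Theta'=W/|Y|^2$, so $\Theta$ is monotone on $[t',t'']$. Hence $|\Theta|<\pi/2$ on the whole interval, and $\alpha'=\operatorname{Re}Y>0$ there. ∎

### 2.3. Few cusps give an invariant curve

Suppose the conclusion of Theorem 1 fails. Then there are a sequence $n\to\infty$ and sources $O_n$, at distance at least $\eta$ from the line $PQ$, such that $N_n:=N_n(O_n)=o(n)$. We pass to subsequences freely. In particular, we may assume that all $O_n$ lie below the axis.

Apply Lemma 4 with $\delta_n=\sqrt{(N_n+1)/n}\to0$. It gives at least $2\delta_nn-1$ good parameters $t_k$. Their final rays pass through the origin $P$, so they have coordinates $(2\pi k+o(1),0)$.

Divide $[0,q]$ into at most $N_n+1$ intervals on which $W$ does not change sign. One of these contains $M_n$ of the $t_k$, where
$$M_n\ge\frac{2\delta_nn-1}{N_n+1}\longrightarrow\infty .$$
By Lemma 5, the final rays between the first and last of these parameters form a graph $p=g_n(\alpha)$ over an interval of $\mathbb R$. It has three properties:

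- $|g_n|\le D$, because the rays meet the table.
- $g_n+g_n''$ does not change sign, by (1).
- $g_n(\alpha+2\pi)\ne g_n(\alpha)$, because $T^n$ is injective.

By the last property, $g_n(\alpha+2\pi)-g_n(\alpha)$ has constant sign. Its integral over its whole domain telescopes, so
$$\int|g_n(\alpha+2\pi)-g_n(\alpha)|\,d\alpha\le4\pi D .$$

For all but at most six of our $M_n$ indices $k$, the domain of $g_n$ contains $[2\pi k-2\pi,2\pi k+6\pi]$. For one of these indices, the part of the last integral over $[2\pi k,2\pi k+2\pi]$ is at most $4\pi D/(M_n-6)$. Translate $\alpha$ by this $2\pi k$.

One of the functions $\pm g_n+D\alpha^2/2$ is convex, and these functions are uniformly bounded on $[-2\pi,6\pi]$. So the $g_n$ are uniformly Lipschitz on $[-\pi,5\pi]$. A subsequence converges uniformly there to a function $G$ with
$$G(0)=0,\qquad G(\alpha+2\pi)=G(\alpha)\quad(0\le\alpha\le2\pi).$$
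Its graph is a closed curve $\Sigma$ around the cylinder of lines. Every line in $\Sigma$ meets the closed table.

**Claim.** $T(\Sigma)=\Sigma$.

Extend $T$ by the identity to the lines that miss the open table. This gives an area-preserving homeomorphism of the cylinder with compact support. On the lines meeting the closed table, it has a continuous lift $(\alpha,p)\mapsto(\hat\alpha,\hat p)$ with $0\le\hat\alpha-\alpha\le2\pi$, by (2).

Apply this lift to $(\alpha,g_n(\alpha))$ for $0\le\alpha\le2\pi$. The continuous function $\hat p-g_n(\hat\alpha)$ never vanishes, since a zero would give a point of $T^{n+1}(J)\cap T^n(J)$, contrary to (3). So it has constant sign. In the limit, $T(\Sigma)$ lies weakly on one side of $\Sigma$, say above it.

Let $U$ be the open region below $\Sigma$. Then $U\subset T(U)$, and $T(U)\setminus U$ has zero area. If the open set $T(U)$ contained a point on or above $\Sigma$, this difference would have positive area. Hence $T(U)=U$, which proves the claim.

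### 2.4. The table is an ellipse

The curve $\Sigma$ contains the oriented diameter $(0,0)$. By invariance it contains its reflection $(\pi,0)$. Thus $G(0)=G(\pi)=G(2\pi)=0$. Integration by parts gives
$$\int_0^\pi(g_n+g_n'')\sin\alpha\,d\alpha=g_n(0)+g_n(\pi)\longrightarrow0 .$$
The integrand does not change sign. Therefore $G+G''=0$ on $(0,\pi)$ in the sense of distributions. The same argument applies on $(\pi,2\pi)$. Hence, for some constants $x_\pm$,
$$G=x_+\sin\alpha\ \text{ on }[0,\pi],\qquad G=x_-\sin\alpha\ \text{ on }[\pi,2\pi].$$

Put $F_\pm=(x_\pm,0)$. Apart from the two oriented diameters, $\Sigma$ consists of the upward rays through $F_+$ and the downward rays through $F_-$. The vertical lines through $F_\pm$ meet the table, so both points lie on the segment $PQ$.

Let $X$ be a point of the open upper arc. The ray $F_+X$ reflects at $X$ to a ray of $\Sigma$. The reflected chord starts at $X$ and meets $PQ$, so it points downward and passes through $F_-$. By the reflection law, $|XF_+|+|XF_-|$ has zero derivative along the upper arc.

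The same holds on the lower arc, and the two constants agree by continuity. So $\gamma$ is an ellipse. This contradiction proves Theorem 1. ∎

### 2.5. Exceptional sources exist

Let $\Delta$ be the curve of constant width with support function $2+\varepsilon\cos3\theta$ about $O$. For small $\varepsilon\ne0$, the points inside $\Delta$ equidistant from $O$ and $\Delta$ form an oval $\gamma$ close to the unit circle.

This oval reflects the rays from $O$ into the inward normals of $\Delta$. Each of these is a double normal, so the next reflection returns it to $O$. Hence $N_n(O)=0$ for even $n$. For odd $n$, the rays are given by $p=\pm3\varepsilon\sin3\alpha$, so $N_n(O)=6$. By Theorem 2, $\gamma$ is not an ellipse. Thus Theorem 1 cannot hold for all interior sources.

## 3. Proof of Theorem 2

Circles are covered by [BST, Theorem 2]. Let $\gamma$ be the ellipse $x^2/A+y^2/B=1$, with $A>B>0$.

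We show that an extra or degenerate cusp would make a certain integral vanish to high order. Its integrand has too few sign changes for this to happen.

### 3.1. Elliptic coordinates

The elliptic coordinates $u\le B\le v\le A$ of $X=(x,y)$ are the eigenvalues of $\operatorname{diag}(A,B)-XX^{\mathsf T}$. They are the parameters $s$ of the confocal conics
$$\frac{x^2}{A-s}+\frac{y^2}{B-s}=1$$
through $X$. The open table is $\{u>0\}$, and $u=v$ only at the foci. On the line at infinity, put $u=-\infty$ and extend $v$ by continuity.

We have $u+v=A+B-x^2-y^2$ and
$$(A-u)(A-v)=(A-B)x^2,\qquad (B-u)(v-B)=(A-B)y^2 .$$
These formulas give the following fact.

**(L)** The functions $\sqrt{A-v}$ and $\sqrt{v-B}$ are Lipschitz near every non-focal point of $\mathbb{RP}^2$. So is $\sqrt{B-u}$ near a finite non-focal point, and so is $(-u)^{-1/2}$ near a point at infinity.

The billiard map preserves the classical integral
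$$\lambda=A\sin^2\alpha+B\cos^2\alpha-p^2$$
(see [BST, §2.1]). For a line through a finite point $X$, this is the quadratic form of the matrix above, evaluated at the unit normal of the line. Thus
$$\lambda=u_X\cos^2\psi+v_X\sin^2\psi, \tag{5}$$
where $\psi$ is the angle between the line and the curve $u=\text{const}$. On the pencil of lines through a point $X$ at infinity, $\lambda=v_X-p^2$. We obtain a second fact.

**(M)** On the pencil through a focus, $\lambda$ is constant. On the pencil through any other point $X$, its critical points are nondegenerate minima with value $u_X$ or nondegenerate maxima with value $v_X$. At all other lines of the pencil, $u_X<\lambda<v_X$.

For $0<\lambda<A$, define
$$I_u=(-\infty,\min(\lambda,B)),\qquad I_v=(\max(\lambda,B),A),$$
and let
$$d\sigma_\lambda(s)=\frac{ds}{\sqrt{|(A-s)(B-s)(\lambda-s)|}} .$$

Consider a projective line with $\lambda\ne B$. Along it, $u$ and $v$ take values in the closures of $I_u$ and $I_v$. The discriminant of its intersection with the conic $s$ has the sign of $(A-s)(B-s)(\lambda-s)$. So it crosses each conic with $s\in I_u\cup I_v$ twice, transversally.

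Combine (5) with the Euclidean metric
$$dl^2=\frac{v-u}4\left(\frac{du^2}{(A-u)(B-u)}+\frac{dv^2}{(A-v)(v-B)}\right).$$
This gives Jacobi's relation along the line:
$$|d\sigma_\lambda(u)|=|d\sigma_\lambda(v)|=\frac{2\,dl}{v-u}. \tag{6}$$
Integrating over the whole line gives
$$\sigma_\lambda(I_u)=\sigma_\lambda(I_v). \tag{7}$$

We need the following form of the classical rule of signs.

**Lemma 6.** *Let $m$ be a step function on $\mathbb R$ that vanishes near $\lambda_0$ and is not almost everywhere zero. Suppose that, as a function of $\zeta=1/(\lambda_0-s)$, it changes sign at most $d$ times. Then $F(\lambda)=\int m\,d\sigma_\lambda$ is analytic near $\lambda_0$ and vanishes there to order at most $d$.*

*Proof.* Analyticity holds because $\lambda$ stays away from the support of $m$. Differentiating under the integral shows that $F^{(j)}(\lambda_0)$ is a nonzero multiple of $\int\zeta^jm\,d\sigma_{\lambda_0}$. There is a nonzero polynomial $R$ of degree at most $d$ with $R(\zeta)m\ge0$ almost everywhere. The integral of $R(\zeta)m$ is positive. So the derivatives of orders $0,\dots,d$ cannot all vanish. ∎

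### 3.2. Two situations to exclude

Parametrize the rays from $O$ by their angle $\theta$. By (5), $\lambda(\theta)$ has exactly four critical points. By [BST, Theorem 1], $W$ vanishes at each of them. It remains to exclude the following two situations at an arbitrary ray, which we label $\theta=0$:

- **(I)** $\lambda'(0)\ne0$ and $W(0)=0$.
- **(II)** $\lambda'(0)=0$ and $W(0)=W'(0)=0$.

Put $r=3$ in (I) and $r=4$ in (II). Let $\lambda_0=\lambda(0)$ and $X=\Gamma_n(0)\in\mathbb{RP}^2$. By (1),
$$\mathbf v(\theta)\cdot\bigl(\mathbf v(0)\times\mathbf v'(0)\bigr)=O(\theta^r).$$
So the final line contains a point $X(\theta)$ at distance $O(\theta^r)$ from $X$ in $\mathbb{RP}^2$. Also, the family of final lines agrees up to $O(\theta^r)$ with a regular parametrization of the pencil through $X$.

Since $\lambda$ is preserved, we can compare the pencils through $O$ and $X$ using (M). It follows that $X$ is not a focus, and that one of the following holds:

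- **(I)** $u_O,u_X<\lambda_0<v_O,v_X$, and $|\lambda(\theta)-\lambda_0|\asymp|\theta|$.
- **(IIa)** $u_O=u_X=\lambda_0<v_O,v_X$, and $\lambda(\theta)-\lambda_0\asymp\theta^2$.
- **(IIb)** $v_O=v_X=\lambda_0>u_O,u_X$, and $\lambda_0-\lambda(\theta)\asymp\theta^2$.

### 3.3. Counting crossings

For small $\theta\ne0$ we have $\lambda=\lambda(\theta)\ne A,B$. Follow the trajectory from $O$ through its $n$ reflections. Then continue forward along the final line until it next reaches $X(\theta)$, passing through infinity if necessary.

Let $a_\theta(s)$ count the points of this path with $u=s\in I_u$. Let $b_\theta(s)$ count those with $v=s\in I_v$. By (6),
$$\int_{I_u}a_\theta\,d\sigma_\lambda=\int_{I_v}b_\theta\,d\sigma_\lambda. \tag{8}$$

The only turning points of $u$ with values inside $I_u$ are the $n$ reflections. These are local minima with value $0$. The function $v$ has no turning points with values inside $I_v$, because reflection preserves the tangential velocity. Each count is odd exactly when $s$ lies between the values at the two ends of the path. Hence, almost everywhere,
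$$\begin{aligned}
a_\theta(s)&=2k+2n\,\mathbf 1_{s>0}+\epsilon_1\mathbf 1_{s>u_O}+\epsilon_2\mathbf 1_{s>u_{X(\theta)}},\\
b_\theta(s)&=2k'+\epsilon_3\mathbf 1_{s>v_O}+\epsilon_4\mathbf 1_{s>v_{X(\theta)}} .
\end{aligned} \tag{9}$$
Here $\epsilon_i=\pm1$, and the integers $k,k'$ are bounded independently of $\theta$.

Restrict to a sequence $\theta\to0$ along which $k,k',\epsilon_1,\dots,\epsilon_4$ are constant. Let $a,b$ be the fixed step functions on $\mathbb R$ obtained from (9) by replacing $X(\theta)$ with $X$.

This replacement changes each side of (8) by $O(|\theta|^3)$. Indeed, the changes are bounded by the $\sigma_\lambda$-measures of the intervals from $u_X$ to $u_{X(\theta)}$ and from $v_X$ to $v_{X(\theta)}$. In (I), these intervals stay away from $\lambda$, and (L) gives $O(|\theta|^3)$. In (II), their distance from $\lambda$ is at least a constant times $\theta^2$, and (L) gives $O(|\theta|^{-1}\theta^4)$.

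For an even integer $e$, define
$$m_\lambda=\begin{cases}a-e&\text{on }I_u,\\ e-b&\text{on }I_v,\\ 0&\text{elsewhere.}\end{cases}$$
By (7) and (8), along our sequence,
$$\int m_\lambda\,d\sigma_\lambda=\begin{cases}O(|\lambda-\lambda_0|^3)&\text{in (I)},\\ O(|\lambda-\lambda_0|^{3/2})&\text{in (II)}.\end{cases} \tag{10}$$

The parity of $e$ gives the key fact.

**(S)** The function $b-e$ does not change sign. The function $a-e$ changes sign at most once, and it does not vanish almost everywhere in any neighbourhood of $0$.

To see this, note that $b-e$ could change sign only by using both of its unit jumps. It would then have to start from $1$ or $-1$, but before both jumps it is even. The same argument shows that $a-e$ cannot pass from positive to negative as $s$ increases, since its remaining jump is upward. Finally, $u_O>0$, so the jump of $a$ at $0$ is at least $2n-1>0$.

### 3.4. The contradiction

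In each case we choose $e$ so that $m_\lambda$ vanishes on a fixed neighbourhood of $\lambda_0$. Then $m_\lambda=m$ is independent of $\lambda$, and Lemma 6 applies. On the support of $m$, we have $\zeta>0$ on $I_u$ and $\zeta<0$ on $I_v$.

We will use two consequences of (10).

**(D1)** Suppose $\lambda_0=B$. Suppose also that near $B$ the function $m_\lambda$ is zero on one of $I_u,I_v$ and constant on the other. Then that constant is zero. Indeed, the $\sigma_\lambda$-measure of the part of either interval near $B$ tends to infinity as $\lambda\to B$, while the rest of the integral stays bounded.

**(D2)** Suppose $\lambda_0\ne A,B$. Suppose also that $m_\lambda$ is a fixed step function vanishing near $\lambda_0$, plus a constant times the indicator of the interval between $\lambda_0$ and $\lambda$. Then that constant is zero. Indeed, the first term contributes an analytic function of $\lambda$, while the interval has measure comparable to $|\lambda-\lambda_0|^{1/2}$.

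**Case (I).** Both $a$ and $b$ are constant and even near $\lambda_0$. Take $e=a(\lambda_0)$ if $\lambda_0\le B$, and $e=b(\lambda_0)$ if $\lambda_0>B$. Then $m_\lambda$ vanishes near $\lambda_0$; for $\lambda_0=B$ this uses (D1).

By (S), $m$ changes sign at most twice as a function of $\zeta$. But (10) says that $F$ vanishes to order at least three. This contradicts Lemma 6.

**Case (IIa).** Take $e=2k+2n$, so that $a-e=-2n\mathbf 1_{s<0}$ for $s<\lambda_0$. If $\lambda_0<B$, then (D2) gives $\epsilon_1+\epsilon_2=0$. If $\lambda_0=B$, then (D1) gives $b=e$ near $B$.

In both cases $m_\lambda$ vanishes near $\lambda_0$. It does not change sign on $I_u$, nor on $I_v$. So it changes sign at most once.

**Case (IIb).** If $\lambda_0=A$, take $e=2k'$. Otherwise take $e=2k'+\epsilon_3+\epsilon_4$. If $B<\lambda_0<A$, then (D2) gives $\epsilon_3+\epsilon_4=0$. If $\lambda_0=B$, then (D1) gives $a=e$ near $B$.

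In all three cases $m_\lambda$ vanishes on $I_v$ and near $\lambda_0$. By (S), it changes sign at most once.

In (IIa) and (IIb), estimate (10) says that the analytic function $F$ vanishes to order at least two. This again contradicts Lemma 6, and Theorem 2 follows. ∎

## 4. Proof of Theorem 3

Consider the ellipsoid $x^2/A+y^2/B+z^2/C=1$, with $A>B>C>0$. We use Jacobi's classical description of its geodesics. The elliptic coordinates satisfy $C\le u\le B\le v\le A$ and
$$x^2=\frac{A(A-u)(A-v)}{(A-B)(A-C)},$$
with the analogous formulas for $y^2$ and $z^2$. The umbilics are the points with $u=v$. The metric is
$$dl^2=\frac{v-u}4\left(\frac{u\,du^2}{(A-u)(B-u)(u-C)}+\frac{v\,dv^2}{(A-v)(v-B)(v-C)}\right).$$

Formula (5) defines a smooth first integral on the unit tangent bundle. Facts (L) and (M) hold with umbilics in place of foci, and (L) also holds for $\sqrt{u-C}$.

Now put $I_0=(-\infty,0)$, $I_u=(C,\min(\lambda,B))$, $I_v=(\max(\lambda,B),A)$ and
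$$d\sigma_\lambda(s)=\sqrt{\frac{|s|}{|(A-s)(B-s)(C-s)(\lambda-s)|}}\;ds .$$
Along a geodesic with $\lambda\ne A,B,C$, relation (6) holds, and $u,v$ oscillate between the ends of $I_u,I_v$.

The replacement for (7) is
$$\sigma_\lambda(I_0)+\sigma_\lambda(I_u)=\sigma_\lambda(I_v). \tag{11}$$
To prove it, take the branch of $\sqrt{-s/((A-s)(B-s)(C-s)(\lambda-s))}$ in the upper half-plane that is positive on $I_0$. It is positive on $I_u$, negative on $I_v$, and imaginary on the rest of the real axis. It is $O(|s|^{-3/2})$ at infinity, so its integral over $\mathbb R$ vanishes by Cauchy's theorem. The real part of this identity is (11).

Let $\rho(\theta)$ be the $n$-th conjugate distance from $O$ in the unit direction $e_\theta$. It is a simple zero of the normal Jacobi field $\partial_\theta\exp_O(le_\theta)$, regarded as a function of $l$. Hence $\rho$ is smooth.

The velocity of the conjugate locus is $\rho'(\theta)$ times the unit tangent of the geodesic. This tangent turns at a nonzero rate with $\theta$, because the zero of the Jacobi field is simple. So singular points are zeros of $\rho'$, and simple zeros of $\rho'$ are ordinary cusps.

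**There are no extra or degenerate singular points.** We exclude (I) and (II) of §3.2, with $\rho'$ in place of $W$. Put $X(\theta)=\exp_O(\rho(0)e_\theta)$ and $X=X(0)$. Since $|X'(\theta)|=O(|\rho(\theta)-\rho(0)|)$, the distance from $X(\theta)$ to $X$ is $O(\theta^r)$. The terminal direction turns at a nonzero rate, so (M) gives the same alternatives (I), (IIa), (IIb).

The crossing counts of the geodesic from $O$ to $X(\theta)$ have the form (9), without the term $2n\mathbf 1_{s>0}$. Define $m_\lambda$ as before on $I_u$ and $I_v$, and put $m_\lambda=-e$ on $I_0$. By (11), estimate (10) holds. By the parity argument in (S), $m_\lambda$ does not change sign within any one of $I_0,I_u,I_v$.

Choose $e$ as in §3.4, with $e=2k$ in (IIa). There is one new subcase, namely (IIa) with $\lambda_0=C$. There $a$ is constant and even on $I_u$, and we take that constant as $e$. As before, $m_\lambda=m$ vanishes near $\lambda_0$. It vanishes on all of $I_u$ in (IIa), and on all of $I_v$ in (IIb). So it has at most two sign changes in (I), and at most one in (II).

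The function $m$ is not almost everywhere zero. Otherwise $e=0$ and $a=0$ on $I_u$, so the left side of (8) would tend to zero. But by (6) that side is at least $2\rho(0)/(A-C)$. Lemma 6 now contradicts (10).

**The four critical points of $\lambda(\theta)$ are singular points.** Let $\lambda'(0)=0$. If $\lambda_0\in\{A,B,C\}$, the geodesic is a principal section, and $\rho'(0)=0$ by symmetry.

Otherwise suppose $\lambda_0=u_O\in(C,B)$; the case $\lambda_0=v_O\in(B,A)$ is the same with $u$ and $v$ interchanged. Since $X'(0)=0$, the terminal direction is critical for $\lambda$ on the unit circle at $X$. By (M), $u_X=\lambda_0$.

Use the time $d\tau=2\,dl/(v-u)$. By (6), the motions of $u$ and $v$ separate. The period of $u$ is $2\sigma_\lambda(I_u)$, which is smooth in $\lambda$ near $\lambda_0$. On the geodesic $\theta=0$, the coordinate $u$ is maximal at both $O$ and $X$. So $X$ is reached after an integer number $j$ of periods.

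Let $Y(\theta)=\exp_O(l(\theta)e_\theta)$ be the point reached after $j$ periods on the geodesic $\theta$. It lies on the curve $u=\lambda_0$. Its position on that curve is given by the separated $v$-motion, so it is a smooth function of $\lambda(\theta)$. Hence $Y'(\theta)=O(\theta)$.

By the Gauss lemma, the component of $Y'$ along the geodesic is $l'$. So $l(\theta)=\rho(0)+O(\theta^2)$. By (5), the geodesic meets the curve $u=\lambda_0$ at an angle $O(\theta)$. So the normal component of $Y'$ is $O(\theta^2)$. This component is the Jacobi field at distance $l(\theta)$. Since $\rho(\theta)$ is a simple zero of that field,
$$\rho(\theta)=l(\theta)+O(\theta^2)=\rho(0)+O(\theta^2).$$
Thus $\rho'(0)=0$. The function $\rho'$ therefore has exactly four zeros, all simple. ∎

## References

[AB] M. Arnold, M. Bialy, *Non-smooth convex caustics for Birkhoff billiard*, arXiv:1708.04280.

[BGG] J. W. Bruce, P. J. Giblin, C. G. Gibson, *On caustics of plane curves*, Amer. Math. Monthly 88 (1981).

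[BST] G. Bor, M. Spivakovsky, S. Tabachnikov, *Cusps of caustics by reflection in ellipses*, J. London Math. Soc. 110 (2024), e70033; arXiv:2406.11074.

[BT] G. Bor, S. Tabachnikov, *On cusps of caustics by reflection: a billiard variation on Jacobi's Last Geometric Statement*, arXiv:2112.07852; published version in Amer. Math. Monthly 130 (2023), 454–467.

[I] N. Innami, *Geometry of geodesics for convex billiards and circular billiards*, Nihonkai Math. J. 13 (2002).

[IK] J. Itoh, K. Kiyohara, *The cut loci and the conjugate loci on ellipsoids*, Manuscripta Math. 114 (2004), 247–264.

[IK2] J. Itoh, K. Kiyohara, *The cut loci on ellipsoids and certain Liouville manifolds*, Asian J. Math. 14 (2010), 257–290.

[S] R. Sinclair, *On the last geometric statement of Jacobi*, Experiment. Math. 12 (2003).

[T] S. Tabachnikov, *On cusps of caustics by reflection in two dimensional projective Finsler metrics*, arXiv:2501.04867.

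[U] A. Uskova, *On the first caustic of elliptical billiards*, arXiv:2606.04132.
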